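\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=2.8cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Aff}{Aff}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Norm}{Norm}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Maps}{Maps}
\DeclareMathOperator{\car}{char}
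\newcommand{\PP}{\mathbb{P}}
\renewcommand{\AA}{\mathbb{A}}
\newcommand{\GG}{\mathbb{G}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cH}{\mathcal{H}}

\title{Cremona groups and rationality over arbitrary fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\setcounter{tocdepth}{1}

\begin{abstract}
Over any ground field, we show that the function field of a ruled variety of dimension at least two is determined by the abstract group of its birational transformations. In particular, for $n\geq2$, a geometrically integral variety $X$ with $\Bir(X)\simeq\Bir(\PP^n)$ is rational if the ground field is algebraically closed of any characteristic, finite, global or local. Over certain other fields this fails, and we describe the form of all counterexamples.

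We also prove that, over algebraically closed fields, rationality in a given dimension $n\geq 2$ is expressed by one first-order sentence about $\Bir(X)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a variety we mean an integral separated scheme of finite type over a field $k$. We identify the group $\Bir(X)$ of birational transformations of a $k$-variety $X$ with $\Aut(k(X)/k)$. A field is \emph{locally finite} if it is algebraic over a finite field.

Regeta, Urech and van Santen proved that a complex variety $X$ with $\Bir(X)\simeq\Bir(\PP^n)$ is birational to $\PP^n$ \cite[Theorem~1.1]{RUS}. The case $\dim X\leq n$ goes back to \cite{Ca,CX}. The proof in \cite{RUS} requires an uncountable algebraically closed field of characteristic zero. Our main result removes these three hypotheses, and it allows the two varieties to have different ground fields.

\begin{theorem}\label{thm:main}
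Let $k$ and $k'$ be fields and let $n\geq1$. If $n=1$, assume that $k$ is not locally finite. Let $X$ be a $k'$-variety such that the groups $\Bir(X)$ and $\Bir(\PP^n_k)$ are isomorphic. Then $X$ is birational to $Z\times\PP^n$ for a $k'$-variety $Z$ whose function field is isomorphic to $k$.
\end{theorem}

For the familiar fields the factor $Z$ disappears.

\begin{corollary}\label{cor:main}
In Theorem~\ref{thm:main}, suppose that $k'=k$ and that $X$ is geometrically integral. Then $X$ is birational to $\PP^n_k$ in each of the following cases:
\begin{enumerate}
\item $k^*/(k^*)^m$ is finite for some $m\geq2$, for instance if $k$ is algebraically closed, local, or perfect of positive characteristic;
\item $k$ has finite transcendence degree over its prime field;
\item $\dim X\leq n$.
\end{enumerate}
\end{corollary}

In general $Z$ cannot be omitted, even if $k'=k$. Example~\ref{ex:counter} gives a field of characteristic zero over which $\Bir(\PP^n)$ is also the group of an irrational variety of dimension $n+1$. For $n=1$ and $k$ finite the conclusion of Theorem~\ref{thm:main} is false, since every finite group is the automorphism group of $k$-curves of arbitrarily large genus \cite{Br}. One case is left undecided, namely $n=1$ with $k$ infinite and locally finite.

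It is also shown in \cite{RUS} that $\Bir(X)$ detects ruledness. Chen, Esser, Regeta, Urech and van Santen \cite[Theorem~1.2]{CERUS} then proved that it determines a ruled variety up to birational equivalence and automorphisms of the ground field. They too work over uncountable algebraically closed fields of characteristic zero. We obtain Theorem~\ref{thm:main} from the following extension of their result.

\begin{theorem}\label{thm:ruled}
Let $Y$ be a $k$-variety such that $k(Y)$ is not locally finite, and let $X$ be a $k'$-variety with $\Bir(X)\simeq\Bir(Y\times\PP^1)$. Then $X$ is birational to $Z\times\PP^1$ for some $k'$-variety $Z$, and there is a field isomorphism $k(Y)\to k'(Z)$ that conjugates $\Bir(Y)$ onto $\Bir(Z)$.
\end{theorem}

The hypothesis on $Y$ is automatic if $\dim Y>0$. If $k$ and $k'$ are algebraically closed, the field isomorphism maps $k$ onto $k'$, since these consist of the elements that have roots of all orders (cf.\ \cite[Lemma~2.1]{CERUS}).

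The core of the paper is a statement about actions of the affine group $\Aff(K)=K\rtimes K^*$ of a field $K$, regarded as an abstract group. For related results on the plane Cremona group see \cite{BD}.

\begin{theorem}\label{thm:aff}
Let $K$ be a field that is not locally finite, and let $\Aff(K)$ act faithfully by birational transformations on a $k$-variety $X$. Then $\car K=\car k$, and $X$ is birational to $Y\times\AA^d$, with $d\geq1$, in such a way that the normal subgroup $K$ has invariant field $k(Y)$ and acts through translations by elements of $k(Y)^d$.
\end{theorem}

Thus a variety $X$ of dimension at least two is ruled if and only if $\Bir(X)$ contains $\Aff(\QQ)$ or $\Aff(\FF_p(t))$, according to the characteristic.

Since $K$ is arbitrary, Theorem~\ref{thm:aff} also applies to fields that are known only through their first-order theory. This strengthens \cite[Theorem~1.1]{RUS} over $\CC$ as well: for $n\geq 2$, isomorphism may be weakened to elementary equivalence.

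\begin{theorem}\label{thm:logic}
For every $n\geq2$ there is a first-order sentence $\varphi_n$ in the language of groups with the following property. A variety $X$ over an algebraically closed field is birational to $\PP^n$ if and only if $\Bir(X)$ satisfies $\varphi_n$.
\end{theorem}

\subsection*{Outline of the proofs and structure of the article}
In \cite{RUS,CERUS}, algebraic families of transformations arise because an uncountable closed subgroup of $\Bir(X)$ has a non-trivial identity component. We replace this by a count of elements of bounded degree.

In Section~\ref{sec:count} we show that the number of elements of $K\subset\Aff(K)$ of degree at most $D$ is not polynomially bounded in $D$. The tool is Siu's inequality, which was applied to degree growth in \cite{Da}. We combine it with a choice of $n$ divisors of maximal intersection number, in analogy with the choice of an Auerbach basis in a normed space. Section~\ref{sec:zero} contains a zero estimate in the style of Masser--W\"ustholz and Philippon \cite{MW,Ph}.

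In Section~\ref{sec:law} we use both to interpolate the addition of $K$, along a generic orbit, by a rational group law. The linear algebra there is borrowed from the Berlekamp--Welch decoder and the bivariate test of Polishchuk--Spielman \cite{PS}. In Section~\ref{sec:vector} we show that the resulting algebraic group is a vector group, which proves Theorem~\ref{thm:aff}. The remaining results are deduced in Section~\ref{sec:char}. There we follow \cite{RUS,CERUS} in exploiting the centralizer and the normalizer of a group of translations.

\section{Notation and preliminary results}\label{sec:prelim}

\subsection{Preliminary results on invariant fields}
We begin with a classical lemma of Artin.

\begin{lemma}\label{lem:artin}
Let $A$ be a group of automorphisms of a field $L$, let $F=L^A$, and let $\Omega$ be a field containing $L$. Then the map
\[
\Omega\otimes_FL\to\Maps(A,\Omega),\qquad \omega\otimes f\mapsto(g\mapsto\omega\, g(f))
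\]
is injective. In particular, $L/F$ is separable.
\end{lemma}

\begin{proof}
Let $f_1,\dots,f_m\in L$ be independent over $F$. Suppose that the functions $g\mapsto g(f_i)$ are dependent over $L$, and take a shortest relation with one coefficient equal to $1$. By minimality its coefficients are $A$-invariant, which is absurd. So the matrix $(g(f_i))_{g,i}$ has rank $m$. Separability follows because $\Omega\otimes_FL$ is reduced.
\end{proof}

Until the end of Section~\ref{sec:vector}, $K$ is a field that is not locally finite, $L/k$ is a finitely generated extension, and $\Aff(K)=U\rtimes T$ acts faithfully on $L$ by $k$-automorphisms. We denote the elements of $U$ and $T$ by $u_b$ and $h_a$, so that $h_au_bh_a^{-1}=u_{ab}$. We often identify $U$ with $K$ and write it additively. Put $F=L^U$; this field is stable under $T$.

\begin{lemma}\label{lem:irred}
The extension $L/F$ is regular, of transcendence degree $d\geq1$. There is a finite set $\Lambda\subset K^*$ such that $L^A=F$ for every non-zero subgroup $A\subseteq U$ that is stable under multiplication by $\Lambda$.
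\end{lemma}

\begin{proof}
For a subgroup $A\subseteq U$, let $F_A$ be the algebraic closure of $L^A$ in $L$. It is finite over $L^A$, so $A$ acts on it through a finite group. Choose an infinite finitely generated subring $R\subseteq K$ for which $F_R$ has minimal transcendence degree over $k$. For $a\in K^*$ we have
\[
F_R=F_{R[a]}\subseteq F_{aR}=h_a(F_R),
\]
and equality holds because the transcendence degrees agree. Hence $F_R$ is stable under $T$, and it is stable under $U$ as $U$ is commutative. The kernel of the action of $U$ on $F_R$ is an ideal of $K$ that contains a finite index subgroup of $R$, so it equals $K$. Therefore $F_R=L^R=F$. Together with Lemma~\ref{lem:artin}, this gives the first assertion.

Let $\Lambda$ be a finite set of non-zero generators of $R$. A subgroup $A$ as in the statement contains $cR$ for some $c\neq0$. Thus $L^A\subseteq h_c(L^R)=F$.
\end{proof}

Let $k_1\subseteq F$ be the algebraic closure of $L^{\Aff(K)}$ in $L$. Then $L/k_1$ is regular by Lemma~\ref{lem:artin}, and the subgroup $T_1\subseteq T$ that fixes $k_1$ pointwise has finite index.

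Fix generators $f=(f_1,\dots,f_s)$ of $L/k$. The $F$-variety $\cX=\Spec F[f]\subseteq\AA^s_F$ is geometrically integral of dimension $d$. For $g\in\Aff(K)$, let $\delta_0(g)\geq1$ be the least integer such that
\begin{equation}\label{eq:pq}
g(f_i)=p_{g,i}(f)/q_g(f)\qquad(1\leq i\leq s)
\end{equation}
for polynomials $p_{g,i},q_g$ over $F$ of degree at most $\delta_0(g)$. Substitution shows that $\delta_0$ is submultiplicative. A \emph{size} is a submultiplicative function $\delta\geq\delta_0$ on $\Aff(K)$ with $\delta(1)\leq2$ and $\delta(g^{-1})=\delta(g)$. We put
\[
U(D)=\{u\in U\mid\delta(u)\leq D\}.
\]
Except in Section~\ref{sec:zero}, we use the size $\delta(g)=2\max\{\delta_0(g),\delta_0(g^{-1})\}$.

\subsection{Preliminary results on algebraic groups}\label{sub:groups}
Algebraic groups are smooth. A \emph{vector group} is a power of $\GG_a$. A birational map between connected algebraic groups that respects the group laws is an isomorphism. For an automorphism $\sigma$ of the ground field $E$, a \emph{$\sigma$-semilinear automorphism} of an $E$-group $G$ is an isomorphism $\psi\colon\sigma^*G\to G$. It acts on $G(E)$ by $g\mapsto\psi(\sigma g)$.

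Let $E$ be infinite of characteristic $p>0$, and let $G$ be a connected commutative unipotent $E$-group killed by $p$. It is \emph{wound} if every morphism $\AA^1\to G$ is constant. We need three results of Tits \cite[Appendix~B]{CGP}.
\begin{itemize}
\item[(T1)] $G$ is the product of a uniquely determined vector subgroup and a wound group. Wound groups remain wound over separable extensions of $E$.
\item[(T2)] If $G$ is wound, it is the zero scheme in some $\GG_a^e$ of an additive polynomial $\sum_{i=1}^eP_i(x_i)$ whose principal part $\sum_{i=1}^ec_ix_i^{p^{m_i}}$ has no non-trivial zero in $E^e$. Here $c_ix_i^{p^{m_i}}$ is the leading term of $P_i$.
\item[(T3)] Every action of a torus on a wound group by group automorphisms is trivial.
\end{itemize}

\section{Translations of small degree}\label{sec:count}

This section is devoted to the following count.

\begin{theorem}\label{thm:count}
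For every $r>0$ there is an integer $D\geq2$ with $\#U(D)>D^r$.
\end{theorem}

The group $U\rtimes T_1$ acts on the function field $L\otimes_{k_1}\bar k_1$ over $\bar k_1$. Let $n\geq 1$ be its transcendence degree. Fix a normal, projectively normal model $\bar X$ in a projective space, with hyperplane class $H$. The group acts on the set of nef divisor classes on normal projective models, identified under pull-back, and it preserves intersection numbers. Write $A\preceq B$ if
\[
(A\cdot C_1\cdots C_{n-1})\leq(B\cdot C_1\cdots C_{n-1})
\]
for all such nef classes $C_i$. Siu's inequality, valid in every characteristic \cite[Theorem~3.5]{JL}, says that for nef classes $A,B$ with $(A^n)>0$ we have
\begin{equation}\label{eq:siu}
B\preceq n\,\frac{(B\cdot A^{n-1})}{(A^n)}\,A .
\end{equation}
Put $\deg g=(gH\cdot H^{n-1})$ and $\ell(g)=\log(n\deg g)$. By \eqref{eq:siu} we have $gH\preceq n\deg(g)H$, so $\ell$ is subadditive. Hence $\nu(g)=\lim_m\ell(g^m)/m$ exists and is invariant under conjugation.

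There is a constant $C_0$ such that
\begin{equation}\label{eq:compare}
\delta(u)\leq C_0\deg u\qquad(u\in U).
\end{equation}
Indeed, let $z_i$ be affine coordinates on $\bar X$. The poles of the functions $u(z_i)$ are bounded by an effective Weil divisor $\Delta$ of degree $\deg u$. A subvariety of degree $e$ is cut out by forms of degree at most $e$. So there is a form $Q$ of degree at most $\deg u$, non-zero on $\bar X$, whose divisor contains $\Delta$. By projective normality each $Q\,u(z_i)$ is a form of the same degree. Passing from the $z_i$ to the $f_i$ multiplies degrees by a bounded factor. The equations $q_u(f)u(f_i)=p_{u,i}(f)$ are linear in the coefficients, so these can be taken in $k_1\subseteq F$. Finally, $u^{-1}=h_{-1}uh_{-1}^{-1}$.

\begin{lemma}\label{lem:dom}
Every finite non-empty family in $U\rtimes T_1$ has members $g_1,\dots,g_n$, repetitions allowed, such that every member $\gamma$ satisfies
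\begin{equation}\label{eq:dom}
\gamma H\preceq n^n(g_1H+\dots+g_nH).
\end{equation}
\end{lemma}

\begin{proof}
Choose the $g_i$ so that $v=(g_1H\cdots g_nH)$ is maximal, and let $A=\sum g_iH$. Then $(A^n)\geq v>0$ and $(\gamma H\cdot A^{n-1})\leq n^{n-1}v$. Now apply \eqref{eq:siu}.
\end{proof}

Suppose that $\gamma_1,\dots,\gamma_m$ satisfy \eqref{eq:dom} and that all the $\gamma_j$ and $g_i$ commute. Applying \eqref{eq:dom} to one factor after another gives $\gamma_1\cdots\gamma_mH\preceq n^{nm}\sum g_{i_1}\cdots g_{i_m}H$, a sum of $n^m$ terms. With $\kappa=(n+1)\log n$, we obtain
\begin{equation}\label{eq:iterate}
\ell(\gamma_1\cdots\gamma_m)\leq\kappa m+\max_{m_1+\dots+m_n=m}\ \sum_{i=1}^n\ell(g_i^{m_i}).
\end{equation}

The next lemma is a weak birational analogue of the rank bound of Dinh and Sibony \cite{DS}.

\begin{lemma}\label{lem:rank}
Let $v\mapsto g_v$ be a homomorphism $\ZZ^{n+1}\to T_1$. Then there are a constant $C$ and infinitely many $v$ with $\nu(g_v)\leq C$ and $\nu(g_{-v})\leq C$.
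\end{lemma}

\begin{proof}
The function $v\mapsto\nu(g_v)$ is subadditive, positively homogeneous and Lipschitz. It extends to a convex positively homogeneous function $\nu$ on $\RR^{n+1}$.

Suppose that $\nu$ is differentiable at points $y_0,\dots,y_n$ with linearly independent differentials $\chi_0,\dots,\chi_n$. Choose $v_0,\dots,v_n\in\ZZ^{n+1}$ with $\chi_i(v_i)>\chi_i(v_j)$ whenever $j\neq i$. For each integer $l\geq1$, apply Lemma~\ref{lem:dom} to the family $(g_{lv_j})_{0\leq j\leq n}$. At least one index is not selected, and some index $i$ is left out for infinitely many $l$. For such $l$ and any $v\in\ZZ^{n+1}$, apply $g_v$ to \eqref{eq:dom} and use \eqref{eq:iterate} with all $\gamma_j$ equal to $g_{v+lv_i}$. As $m\to\infty$ we get
\[
\nu(v+lv_i)\leq\kappa+\max_{j\neq i}\nu(v+lv_j).
\]
Divide by $l$ and let $v/l$ tend to an arbitrary $y\in\RR^{n+1}$. This gives $\nu(y+v_i)\leq\max_{j\neq i}\nu(y+v_j)$. But $\nu(\lambda y_i+v_j)-\lambda\nu(y_i)\to\chi_i(v_j)$ as $\lambda\to\infty$, which contradicts the choice of the $v_j$.

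Hence all differentials of $\nu$ vanish on some $w\neq0$. Since $\nu$ is Lipschitz and differentiable almost everywhere, it vanishes on $\RR w$. Take the lattice points within a fixed distance of this line.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
The field $K$ contains a ring $R$ equal to $\ZZ$ or $\FF_p[t]$. Suitable powers of $n+1$ distinct primes of $R$ generate a subgroup $\ZZ^{n+1}\subseteq T_1$. By Lemma~\ref{lem:rank}, there are a constant $C$ and infinitely many fractions $a=\alpha/\beta$, with $\alpha,\beta\in R$ coprime, such that $h_a\in T_1$ and $\nu(h_a^{\pm1})\leq C$. Replacing $a$ by $a^{-1}$ if necessary, we can fix one for which $q=\#(R/\alpha R)$ satisfies
\[
\log q>r(\kappa+2nC+1).
\]
Let $I\subset R$ be a set of representatives modulo $\alpha$. The $q^m$ sums $\xi=\sum_{j=0}^{m-1}b_ja^j$ with $b_j\in I$ are distinct. Indeed, $R[1/\beta]/(a)=R/\alpha R$, so the digits $b_j$ can be read off successively.

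For $b\in I$ we have $\nu(u_b)=0$: either $u_b$ has finite order, or it is conjugate under $T_1$ to a proper power of itself. Hence, uniformly in $b\in I$ and $0\leq j,l\leq m$,
\[
\ell(u_{ba^j}^{\,l})\leq\ell(h_a^j)+\ell(u_b^l)+\ell(h_a^{-j})\leq2Cm+o(m).
\]
Each $u_\xi$ is a product of $m$ members of the commuting family $(u_{ba^j})_{b\in I,\,0\leq j<m}$. Lemma~\ref{lem:dom} and \eqref{eq:iterate} give $\ell(u_\xi)\leq(\kappa+2nC)m+o(m)$. By \eqref{eq:compare}, for large $m$ all $u_\xi$ lie in $U(D)$ with $D=\lfloor\exp((\kappa+2nC+1)m)\rfloor$, and $q^m>D^r$.
\end{proof}

\section{A zero estimate}\label{sec:zero}

In this section $\delta$ is an arbitrary size and $\Omega$ is an algebraic closure of $L$. We show that a polynomial of moderate degree cannot vanish on a large piece of the generic orbit without vanishing on all of it.

\begin{proposition}\label{prop:zero}
There is an integer $c\geq1$ with the following property. Let $m,D\geq2$ and $\#U(D)>(mD)^c$. If a polynomial $P$ over $\Omega$ of degree at most $m$ satisfies $P(uf)=0$ for all $u\in U(D^c)$, then $P(uf)=0$ for all $u\in U$.
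\end{proposition}

\begin{proof}
The scheme $\Xi=\Spec(\Omega\otimes_FL)$ is a localization of $\cX_\Omega$, so it is irreducible and noetherian of dimension at most $d$. We regard $u\in U$ as the point $\omega\otimes g\mapsto\omega\,u(g)$ of $\Xi$. By Lemmas~\ref{lem:artin} and~\ref{lem:irred}, every non-zero $\Lambda$-stable subgroup of $U$ is dense in $\Xi$.

The ring automorphism $1\otimes u$ induces a homeomorphism $\tau_u$ of $\Xi$ with $\tau_u(v)=v+u$. For $a\in\Lambda$, extend $h_a$ to $\Omega$. Then $h_a\otimes h_a$ induces a homeomorphism $\theta_a$ with $\theta_a(v)=av$ and $\theta_a\tau_u\theta_a^{-1}=\tau_{au}$. For a closed set $W$ put $\Stab W=\{u\in U\mid\tau_uW=W\}$.

Say that a closed subset of $\Xi$ has \emph{complexity at most $e$} if it is the zero set of a family of polynomials over $\Omega$, of degree at most $e$, in $1\otimes f$. This property is stable under arbitrary intersections. The denominators in \eqref{eq:pq} are units on $\Xi$, so $\tau_u$ and $\theta_a$ multiply complexities by at most $\delta(u)$ and $\delta(h_a)$. In affine $s$-space, the degrees of the components of the zero set of polynomials of degree at most $e$ add up to at most $e^s$, and an irreducible variety is cut out by polynomials of degree at most its own degree \cite{He}. Thus the number and the complexities of the components of a closed set are polynomially bounded in terms of its complexity.

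Call a quantity \emph{small} if it is at most $(mD)^{c'}$, with $c'$ independent of $m$, $D$ and $P$. Let $C=\max_{a\in\Lambda}\delta(h_a)^2$ and $\Sigma=U(C^dD)$. Let $\Sigma_i$ be the set of sums of $i$ elements of $\Sigma$. For $c$ large we have $\Sigma_d\subseteq U(D^c)$. It therefore suffices to show that $\#U(D)$ is small whenever the zero set $V$ of $P$ contains $\Sigma_d$ and differs from $\Xi$.

\emph{Step 1.} For $0\leq i\leq d$, the set $V_i=\bigcap_{u\in\Sigma_i}\tau_u^{-1}V$ has small complexity and contains $\Sigma_{d-i}$. Let $d_i$ be the largest dimension of a component of $V_i$ that meets $\Sigma_{d-i}$. Since $d>d_0\geq\dots\geq d_d\geq0$, we have $d_i=d_{i+1}$ for some $i$. Let $W$ be a component of $V_{i+1}$ of this dimension through a point $u_0\in\Sigma_{d-i-1}$. For $u\in\Sigma$, the set $\tau_uW$ lies in $V_i$ and meets $\Sigma_{d-i}$, so it is a component of $V_i$. Hence $\Sigma$ meets a small number of cosets of $\Stab W$. Thus $W_0=\tau_{-u_0}W$ has the following property for $j=0$:
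\begin{itemize}
\item[$(*_j)$] $W_j$ is an irreducible closed set of small complexity and of dimension less than $d-j$, it contains $0$, and $U(C^{d-j}D)$ meets a small number of cosets of $\Stab W_j$.
\end{itemize}

\emph{Step 2.} Suppose that $(*_j)$ holds and that $\theta_aW_j\neq W_j$ for some $a\in\Lambda$. Let $W_{j+1}$ be a component of $W_j\cap\theta_aW_j$ through $0$. It has small complexity and smaller dimension than $W_j$. Since $a^{-1}U(C^{d-j-1}D)\subseteq U(C^{d-j}D)$, the set $U(C^{d-j-1}D)$ meets a small number of cosets of $A=\Stab W_j\cap a\Stab W_j$. The group $A$ permutes the components of $W_j\cap\theta_aW_j$, so $A\cap\Stab W_{j+1}$ has small index in $A$. Hence $(*_{j+1})$ holds.

After fewer than $d$ steps we reach a set $W_j$ that is invariant under all $\theta_a$, $a\in\Lambda$. Its stabilizer is $\Lambda$-stable. It is also contained in $W_j\neq\Xi$, so it is not dense, and therefore it is zero. Now $(*_j)$ says that $\#U(D)$ is small.
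\end{proof}

\section{Construction of a group law}\label{sec:law}

Each $u\in U$ acts on $\cX$ as the $F$-birational map $z\mapsto uz=(p_{u,i}(z)/q_u(z))_i$. Let $x\in\cX(L)$ be the point with coordinates $f$. Every $v\in U$ is a local isomorphism at each point $ux$, and $v(ux)=(u+v)x$ because $U$ is commutative. The orbit $Ux$ is dense in $\cX_L$ by Lemma~\ref{lem:artin}. We give $U$ the topology induced by $u\mapsto ux$. Then $U$ is irreducible and its translations are homeomorphisms, so every non-empty open subset generates $U$. Our goal is the following theorem.

\begin{theorem}\label{thm:law}
There are a connected commutative algebraic group $G$ over $L$, an injective homomorphism $\iota\colon U\to G(L)$ with dense image, and a birational map $\cX_L\dashrightarrow G$ under which each $u$ becomes the translation by $\iota(u)$. For every $a\in K^*$, the group $G$ has an $h_a$-semilinear automorphism that sends $\iota(u)$ to $\iota(au)$ for all $u$.
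\end{theorem}

Let $M=\Frac(L\otimes_FL)$ be the function field of $\cX_L$. We identify $L$ with $L\otimes1$ and write $y=1\otimes f$ for the generic point of $\cX_L$.

\begin{lemma}\label{lem:interp}
For each $i\leq s$ there are regular functions $P_0$ and $P_1\neq0$ on $\cX_L\times\cX_L$ such that, in $M$,
\begin{equation}\label{eq:interp}
P_1(ux,y)\,(uy)_i=P_0(ux,y)\qquad\text{for all }u\in U.
\end{equation}
\end{lemma}

\begin{proof}
The group $\Aff(K)$ acts diagonally on the finitely generated extension $M/k$, which has generators $(x,y)$. Thanks to the factor $2$ in its definition, $\delta$ is also a size for this action. Take $c$ such that Proposition~\ref{prop:zero} holds for both $L$ and $M$.

Let $\cP_m$ be the $L$-vector space of functions on $\cX_L$ given by polynomials of degree at most $m$. Its dimension $\eta(m)$ is a polynomial in $m$ for large $m$. So there is an integer $\lambda\geq2$ such that
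\begin{equation}\label{eq:hilbert}
\eta(\lambda j+j)^2<2\,\eta(\lambda j)^2\qquad\text{for all }j\geq1 .
\end{equation}
By Theorem~\ref{thm:count} there is $D\geq2$ with $\#U(D)>((\lambda+1)D^{c+1})^c$. Put $j=D^c$ and $m=\lambda j$. By Proposition~\ref{prop:zero}, no non-zero element of $\cP_{m+j}$ vanishes on $U(j)x$. Hence there is a subset $S\subseteq U(j)$ with exactly $\eta(m+j)$ elements such that no non-zero element of $\cP_{m+j}$ vanishes on $Sx$.

We look for $P_0,P_1\in\cP_m\otimes_L\cP_m$ such that, for every $v\in S$, the function
\begin{equation}\label{eq:first}
z\mapsto P_1(z,vx)\,p_{v,i}(z)-P_0(z,vx)\,q_v(z)
\end{equation}
is zero in $\cP_{m+j}$. These are $\eta(m+j)^2$ linear conditions on $2\eta(m)^2$ unknowns. By \eqref{eq:hilbert} there is a non-zero solution. If $P_1$ were zero, then $P_0(z,vx)=0$ for all $v\in S$, and so $P_0=0$. Thus $P_1\neq0$.

Now let $u\in U(j)$. Evaluate \eqref{eq:first} at $z=ux$ and use $v(ux)=u(vx)$. We find that the function
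\[
z\mapsto P_1(ux,z)\,p_{u,i}(z)-P_0(ux,z)\,q_u(z),
\]
which lies in $\cP_{m+j}$, vanishes on $Sx$. So it is zero, and \eqref{eq:interp} holds for all $u\in U(j)$.

In other words, the polynomial $P_1(Z,y)Z'_i-P_0(Z,y)\in M[Z,Z']$, of degree at most $m+1$, vanishes at $u(x,y)$ for all $u\in U(D^c)$. By Proposition~\ref{prop:zero} for $M$, it vanishes there for all $u\in U$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:law}]
The quotients $P_0/P_1$, for $i=1,\dots,s$, define a rational map $\mu\colon\cX_L\times\cX_L\dashrightarrow\cX_L$. For $u$ in a non-empty open subset of $U$, the map $\mu(ux,\cdot)$ is the birational map $u$. Moreover, $\mu(ux,vx)=(u+v)x$ whenever no $P_1$ vanishes at $(ux,vx)$. Since $Ux$ is dense, $\mu$ is commutative and associative.

The map $(z,z')\mapsto(z,\mu(z,z'))$ is dominant, so it restricts to a finite flat morphism between dense open subsets. Its degree can be computed on a general fibre $z=ux$, and it equals $1$. Thus $\mu$ is a birational group law. By Weil's theorem \cite[\S5.1, Theorem~5]{BLR}, there is a birational map from $\cX_L$ to an algebraic group $G$ over $L$ that transforms $\mu$ into the group law. For $u$ in a non-empty open subset of $U$, the map $u$ becomes the translation by the image of $ux$. As this subset generates $U$, every $u$ becomes the translation by some $\iota(u)\in G(L)$. The homomorphism $\iota$ is injective and has dense image.

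For $g=h_a$, formula \eqref{eq:pq} defines a birational map $\cX_L\dashrightarrow h_a^*\cX_L$. It sends the point $u_{ab}x$ to $u_{ab}h_a(f)=h_a(u_bx)$. Its inverse is a birational map $h_a^*G\dashrightarrow G$ that sends $h_a(\iota(u))$ to $\iota(au)$ for general $u$. By density it respects the group laws. So it is an isomorphism, and the formula holds for all $u$.
\end{proof}

\section{Algebraic groups with many semilinear automorphisms}\label{sec:vector}

We keep the notation of Theorem~\ref{thm:law}. In this section we identify $G$ and prove Theorem~\ref{thm:aff}.

\begin{proposition}\label{prop:vector}
The group $G$ is a vector group, and $\car K=\car k$.
\end{proposition}

The main difficulty is that $L$ is imperfect in positive characteristic, so that wound groups have to be excluded.

\begin{lemma}\label{lem:wound}
Let $W$ be a commutative wound group over $L$ killed by $p=\car L$. There is a finite-dimensional space of additive functions on $W$ that generates $\OO(W)$ and is stable under all semilinear automorphisms. Consequently, there is an embedding $W\subseteq\GG_a^e$ in which every $\sigma$-semilinear automorphism has the form $g\mapsto\phi\,\sigma(g)$ with $\phi\in\GL_e(L)$.
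\end{lemma}

\begin{proof}
Write $\OO(W)=L[x_1,\dots,x_{e'}]/(P)$ as in (T2). This ring is free over the polynomial ring $L[x_2,\dots,x_{e'}]$, with basis $x_1^j$, $0\leq j<p^{m_1}$. By uniqueness of this normal form, every additive function on $W$ is a sum $Y'(x_1)+Y''(x_2,\dots,x_{e'})$ of additive polynomials with $\deg Y'<p^{m_1}$.

A semilinear automorphism induces a ring automorphism of $\OO(W)$, which restricts to some automorphism $\rho$ of $L$. Let $Y'_i+Y''_i$ be the image of $x_i$. Then $P^\rho(Y'')=-P^\rho(Y')$ in $\OO(W)$. The right side lies in the span of finitely many fixed powers of $x_1$. Hence the polynomial $P^\rho(Y'')$ has bounded degree.

On the other hand, if some $Y''_i$ is non-zero, then this degree equals $N=\max_ip^{m_i}\deg Y''_i$. Indeed, the coefficient of $x_j^N$ is $\sum_i\rho(c_i)b_{ij}^{p^{m_i}}$, where $b_{ij}$ is the coefficient of $x_j^{N/p^{m_i}}$ in $Y_i''$. For some $j$ the $b_{ij}$ are not all zero, and then this sum is non-zero by (T2).

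So the images of the $x_i$ under all semilinear automorphisms have bounded degree. Their span is the required space.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:vector}]
\emph{Case 1: $\car K=0$.} It suffices to show that $G$ is unipotent. Then $\car k=0$ because $U$ is torsion-free, and $G$ is a vector group.

Suppose that $G$ is not unipotent, and let $\Omega$ be an algebraic closure of $L$. If $G$ is not affine, let $B$ be the largest quotient of $G_\Omega$ that is an abelian variety. If $G$ is affine, let $B$ be its largest quotient that is a torus. Then $B\neq0$. The quotient map is defined over a finite extension $L'$ of $L\bar k_1$, over which we may assume that the torus is split. We get a homomorphism $j\colon U\to B(L')$ with dense and divisible image.

There are a group $B_0$ over $\bar k_1$, again an abelian variety or a torus, and a homomorphism $\tau\colon B_{0,L'}\to B$, injective on geometric points, such that $B(L')/\tau B_0(\bar k_1)$ has no non-zero divisible subgroup. For tori this holds because $L'^*/\bar k_1^*$ is free abelian. For abelian varieties take the $L'/\bar k_1$-trace: its kernel is infinitesimal, and the quotient is finitely generated by the Lang--N\'eron theorem \cite{Co}. Hence $j=\tau j_0$ with $j_0\colon U\to B_0(\bar k_1)$. As $j(U)$ is dense, $\tau$ is bijective on geometric points and $j_0(U)$ is dense in $B_0\neq0$.

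Choose an integer $a\geq2$, invertible in $k$, with $h_a\in T_1$. Since $L/k_1$ is regular, $h_a$ extends to some $\sigma\in\Aut(\Omega/\bar k_1)$. Theorem~\ref{thm:law} gives an isomorphism $\psi\colon\sigma^*B\to B$ with $\psi(\sigma j(u))=a\,j(u)$. The homomorphisms $\psi\circ\sigma^*\tau$ and $\tau\circ[a]$ from $B_{0,\Omega}$ to $B$ agree on $j_0(U)$, so they are equal. The first is injective on points and the second is not, a contradiction.

\emph{Case 2: $\car K=p>0$.} Here $G$ is killed by $p$. Hence it is unipotent and $\car k=p$. Suppose that it is not a vector group. By (T1) we may divide by its maximal vector subgroup and assume that $G$ is wound and non-trivial. The map $\iota$ remains injective, since its kernel is a proper ideal of $K$. Embed $G$ in $\GG_a^e$ by Lemma~\ref{lem:wound}. There are matrices $\phi_a\in\GL_e(L)$ with
\begin{equation}\label{eq:swap}
\iota(ab)=\phi_a\,h_a(\iota(b))\qquad(a\in K^*,\ b\in K).
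\end{equation}
We use the symmetry of the left side to construct a wound group on which $K^*$ acts by $L$-automorphisms.

For a finite non-empty set $J\subset K^*$, let $G_J\subseteq G^J$ be the closure of the image of $a\mapsto(\iota(ab))_{b\in J}$, $a\in K$. It is an algebraic group of positive dimension. The rings $\OO(G_J)$ form a directed system of subrings of $\Maps(K,L)$. Let $\cH$ be their union.

Restriction of functions to $K^*$ is injective on $\cH$, because $G_J$ has no isolated point. By \eqref{eq:swap}, it maps $\cH$ into the $L$-algebra generated by the entries of $a\mapsto\phi_a$ and by the functions $a\mapsto h_a(g)$, $g\in L$. This algebra is reduced, and it is a quotient of a polynomial ring in $e^2$ variables over $L\otimes_kL$. So it is essentially of finite type over $L$. It follows that $\cH$ embeds in a finite product of finitely generated field extensions of $L$.

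In particular, the minimal idempotents of $\cH$ define a finite partition of $K$. The ring $\cH$, and hence this partition, is invariant under the doubly transitive group $\Aff(K)$. As $K$ is infinite, the partition is trivial. Thus all $G_J$ are connected and $\cH$ is a domain. It then embeds in one of the factors above, so $\Frac\cH$ is finitely generated over $L$. Consequently there is $J$ such that $G_{J'}\to G_J$ is birational, hence an isomorphism, for all $J'\supseteq J$. This means that $\cH=\OO(G_J)$.

Multiplication on $K$ preserves $\cH$. So it defines a faithful action of $K^*$ on the wound group $G_J\subseteq G^J$ by automorphisms over $L$. By Lemma~\ref{lem:wound}, this action comes from a linear action on a vector space spanned by $G_J$. The closure of $K^*$ in the general linear group is a commutative algebraic group that acts faithfully on $G_J$. It has an element of infinite order, so its identity component is not unipotent and contains a non-trivial torus. This contradicts (T3).
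\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:aff}]
Let $L=k(X)$. It remains to descend from $L$ to $F$. By Proposition~\ref{prop:vector} we have $M=L(\zeta_1,\dots,\zeta_d)$, where $(1\otimes u)\zeta_j-\zeta_j\in L\otimes1$ for all $u\in U$.

The common denominators of the $\zeta_j$ form a non-zero ideal of $L\otimes_FL$ that is stable under all $1\otimes u$. Take a non-zero element $\sum a_i\otimes b_i$ of this ideal with a minimal number of terms, normalized so that $b_1=1$. Applying $1\otimes u-1$ gives a shorter element, hence zero. So all $b_i$ lie in $F$ and the element is a unit. Therefore $\zeta_j\in L\otimes_FL$.

Write each $\zeta_j$ as a sum $\sum a_i\otimes w_i$ with the $a_i$ independent over $F$. Then $u(w_i)-w_i\in F$ for all $u$. Let $w$ be the tuple of all the $w_i$ that occur. Since $M=\Frac(L\otimes_FF[w])$, linear disjointness gives $L=F(w)$.

Let $G_0$ be the closure of the subgroup $\{u(w)-w\mid u\in U\}$ in a vector group over $F$, and let $\mathcal W=\Spec F[w]$. By Lemma~\ref{lem:artin}, $\mathcal W_L$ is the closure of the orbit of $w$, that is, $\mathcal W_L=w+G_{0,L}$. Thus $\mathcal W$ is a $G_0$-torsor. The $\zeta_j$ define a $U$-equivariant birational morphism $\mathcal W_L\to G$. Up to a translation it is a homomorphism $G_{0,L}\to G$, so $G_{0,L}\simeq G$. As $L/F$ is separable, $G_0$ is a vector group; in positive characteristic this uses (T1). Torsors under vector groups over a field are trivial. Hence $\mathcal W\simeq\AA^d_F$, with $U$ acting by translations. Take for $Y$ a $k$-variety with function field $F$.
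\end{proof}

\section{Characterization of rationality and ruledness}\label{sec:char}

We now deduce the remaining statements of the introduction.

\subsection{Recognizing a ruling}
The following notion isolates the group theoretical properties that we use.

\begin{definition}
A \emph{ruling pair} in a group $\Gamma$ is a pair $(U,T)$ of non-trivial commutative subgroups such that:
\begin{enumerate}
\item $T$ normalizes $U$ and acts simply transitively on $U\smallsetminus\{1\}$;
\item $U$ is its own centralizer in $\Gamma$;
\item the normalizer $\Norm(U)$ normalizes $UT$.
\end{enumerate}
\end{definition}

By (1), an endomorphism of $U$ that commutes with $T$ is zero or lies in $T$. So $K=T\cup\{0\}$ is a subfield of $\End(U)$, called the \emph{field of the pair}. The space $U$ is a line over $K$, and $UT\simeq\Aff(K)$. By (3), $\Norm(U)$ acts on $U$ by $K$-semilinear maps. By (2), the kernel of the resulting action on the field $K$ is $UT$.

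\begin{lemma}\label{lem:standard}
Let $K$ be an infinite field with a subfield $k$. In $\Aut(K(t)/k)$, the translations $t\mapsto t+b$ and the homotheties $t\mapsto at$ over $K$ form a ruling pair $(U,T)$ with field $K$. Moreover, $\Norm(U)/UT=\Aut(K/k)$, with its natural action on $K$.
\end{lemma}

\begin{proof}
An element $\gamma\in\Norm(U)$ preserves $K(t)^U=K$. So $\gamma(t)$ is a M\"obius function of $t$. Its pole is invariant under all translations, whence $\gamma(t)=\alpha t+\beta$ with $\alpha,\beta\in K$. Conversely, every such $\gamma$ normalizes $U$, and it acts on $U=K$ by $b\mapsto\alpha^{-1}\gamma(b)$. All assertions follow.
\end{proof}

\begin{proposition}\label{prop:recognize}
Let $L/k$ be finitely generated, and let $(U,T)$ be a ruling pair in $\Aut(L/k)$ whose field $K$ is not locally finite. Then $L=F(t)$ with $F=L^U$, and $U$ is the group of all translations of $t$ over $F$. The subfields $K$ and $F$ of $\End(U)$ coincide, and $\Norm(U)/UT=\Aut(F/k)$.
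\end{proposition}

\begin{proof}
By Theorem~\ref{thm:aff} we have $L=F(t_1,\dots,t_d)$, and $U$ is contained in the group $F^d$ of translations. By (2) it equals $F^d$. In particular $F$ is infinite. The subgroup $\GL_d(F)\subseteq\Aut(L/k)$ normalizes $U$. So every $F$-linear automorphism of $U$ is $K$-semilinear.

Let $\theta$ be an $F$-linear endomorphism such that $\theta$ and $\theta-1$ are invertible. Identifying $U$ with $K$, we get $c\,\sigma(b)=b+c'\sigma'(b)$ for all $b\in K$, where $c,c'\in K^*$ and $\sigma,\sigma'\in\Aut(K)$. Dedekind's independence of characters forces $\sigma=\mathrm{id}$, so $\theta\in K$. Since $F$ is infinite, every $F$-linear endomorphism is a difference of two such $\theta$. Thus the matrix ring $M_d(F)$ lies in the commutative field $K$, and $d=1$. Now $U$ is a line over both $F$ and $K\supseteq F$, so $K=F$. The last claim follows from Lemma~\ref{lem:standard}.
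\end{proof}

\subsection{The proofs of Theorems~\ref{thm:main} and~\ref{thm:ruled}}

\begin{proof}[Proof of Theorem~\ref{thm:ruled}]
Let $K=k(Y)$. The isomorphism carries the pair of Lemma~\ref{lem:standard} to a ruling pair in $\Bir(X)$. By Proposition~\ref{prop:recognize} we have $k'(X)=F(t)$, and we get an isomorphism $K\to F$ between the fields of the two pairs. It is compatible with the actions of the normalizers, so it conjugates $\Aut(K/k)$ onto $\Aut(F/k')$. Take for $Z$ a $k'$-variety with function field $F$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply the preceding proof to $K=k(x_1,\dots,x_{n-1})$. It identifies $k'(X)$ with $K(t)$ in such a way that $k'\subseteq K$ and $\Aut(K/k')=\Aut(K/k)$. It suffices to prove that $k'\subseteq k$. Then $k$ is the function field of a $k'$-variety $Z$, and $k'(X)=k'(Z\times\PP^n)$.

For $n=1$ there is nothing to prove. If $k$ is infinite or $n\geq3$, the translations $x_i\mapsto x_i+b$ with $b\in k(x_j\mid j\neq i)$ show that the fixed field of $\Aut(K/k)$ is $k$, and we are done.

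Let $n=2$ and let $k$ be finite of characteristic $p$. If $k'$ is finite, then $k'\subseteq k$. Otherwise $K$ is finite over $k'$. Then $\Bir(X)$ preserves $K$ and contains $\PGL_2(K)$ with finite index. So the translation group $U$ has finite index in the centralizer of each of its non-trivial elements, and the same must hold in $\Bir(\PP^2_k)$. But there the maps $(x_1,t)\mapsto(x_1+(t^p-t)^j,t)$, $j\geq1$, commute with $t\mapsto t+1$ and lie in distinct cosets of $U$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
As $X$ is geometrically integral, it suffices to show that $\dim Z=0$. This is clear in cases (2) and (3). If $\dim Z>0$, then $k(Z)$ has infinitely many inequivalent discrete valuations. By weak approximation, $k(Z)^*/(k(Z)^*)^m$ is then infinite for all $m\geq2$. This settles case (1).
\end{proof}

\begin{example}\label{ex:counter}
Let $C$ be a smooth projective complex curve of genus at least $3$ without non-trivial automorphisms. Let $k$ be the union of the function fields of the powers $C^m$, so that $k(C_k)\simeq k$. Put $X=C_k\times\PP^n_k$. Rational maps from projective space to $C$ are constant. So every element of $\Bir(X)$ induces an automorphism of $C_k$, which is trivial. Therefore
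\[
\Bir(X)=\Bir(\PP^n_{k(C_k)})\simeq\Bir(\PP^n_k),
\]
although $X$ is a geometrically irrational $k$-variety of dimension $n+1$.
\end{example}

\subsection{The proof of Theorem~\ref{thm:logic}}

\begin{proof}[Proof of Theorem~\ref{thm:logic}]
The sentence $\varphi_n$ says that there are elements $a_1,\dots,a_n,u$ with the following properties. Here $T$ is the centralizer of $a_1,\dots,a_n$, and $U$ consists of $1$ and the $T$-conjugates of $u$.
\begin{enumerate}
\item[(i)] $(U,T)$ is a ruling pair, and $A=\Norm(U)/UT$ is not solvable of derived length at most $4$.
\item[(ii)] If $n\geq3$, then $A$ satisfies $\varphi_{n-1}$.
\item[(iii)] If $n=2$, then there is an element $w$ such that, in the field of the pair, the fixed field $E$ of $A_0=wUw^{-1}\cap\Norm(U)$ satisfies $E=\{e^2\mid e\in E\}$.
\end{enumerate}
The group $A$, the field of the pair and the action on it are interpretable using the parameters. So this is a first-order sentence.

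Let $k$ be algebraically closed. We first check $\varphi_n$ in $\Aut(K(t)/k)$, where $K=k(x_1,\dots,x_{n-1})$. Let $u$ be $t\mapsto t+1$, and let the $a_i$ be the homotheties with ratios $x_1,\dots,x_{n-1},x_1+1$. An element $\gamma$ that commutes with the $a_i$ preserves $K$, the fixed field of $a_1$. The zero and the pole of $\gamma(t)$ are fixed by $a_1$, so $\gamma(t)=\alpha t^{\epsilon}$ with $\epsilon=\pm1$. It follows that $\gamma(a)=a^\epsilon$ for each of the $n$ ratios $a$. Since $x_1^{-1}+1\neq(x_1+1)^{-1}$, we have $\epsilon=1$, and $\gamma$ is a homothety.

Thus $(U,T)$ is the pair of Lemma~\ref{lem:standard} and $A=\Bir(\PP^{n-1})$. This gives (i), and (ii) by induction. For (iii), let $w$ exchange $x_1$ and $t$. Then $A_0$ consists of the maps $x_1\mapsto x_1+b$ with $b\in k$, and $E=k$.

Conversely, let $L=k(X)$ and suppose that $\Aut(L/k)$ satisfies $\varphi_n$. The non-commutative group $A$ acts faithfully on the field of the pair, so this field is not locally finite. By Proposition~\ref{prop:recognize} we have $L=F(t)$ and $A=\Aut(F/k)$. If $n\geq3$, we conclude by induction.

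Let $n=2$. The field $E=F^{A_0}$ is finitely generated over $k$ and all its elements are squares, so $E=k$. Since $A\neq1$, the field $F$ is transcendental over $k$. Hence $A_0$ acts on $F$ through an infinite group. Being an infinite group of translations of $w(t)$ over $w(F)$, the group $A_0$ has fixed field $w(F)$ in $L$. By Lemma~\ref{lem:artin}, applied to the action of $A_0$ on $F$, the fields $F$ and $w(F)$ are linearly disjoint over $k$. As $L$ has transcendence degree one over $w(F)$, the field $F$ is the function field of a curve over $k$.

This curve has infinitely many automorphisms, so its genus is at most one. The automorphism group of a curve of genus one is an extension of a group of order dividing $24$ by a commutative group. It has derived length at most $4$, which (i) excludes. Therefore $F=k(x_1)$, and $X$ is birational to $\PP^2$.
\end{proof}

\end{document}
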